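\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\A}{{\mathbb A}}
\newcommand{\Br}{\mathrm{Br}}
\newcommand{\Brn}{\mathrm{Br}_{\mathrm{nr}}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cZ}{\mathcal{Z}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}

\begin{document}

\title[Hecke correspondences and good reduction]{Rational connectedness of Hecke correspondences with applications to the finiteness of groups with good reduction}
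\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the Hecke modifications with moving poles between two general torsors under a simply connected group on a curve form a rationally connected variety. We deduce that Colliot-Th\'el\`ene's conjecture on the Brauer--Manin obstruction implies the Finiteness Conjecture for groups with good reduction, the Properness Conjecture, and the finiteness of the genus, for groups of all types over function fields of curves over number fields. For curves over pseudo $S$-closed fields of type (F), we obtain the first two statements unconditionally.
\end{abstract}

\maketitle

\section{Introduction}\label{S-1}

Let $K$ be a field with a set $V$ of discrete valuations. A reductive $K$-group has {\it good reduction} at $v \in V$ if it extends to a reductive group scheme over the valuation ring of the completion $K_v$. Chernousov, A.~Rapinchuk and I.~Rapinchuk have conjectured that a given group has only finitely many $K$-forms with good reduction at all $v \in V$ (in good characteristic) in two situations:

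\vskip2mm

\noindent (G) $K$ is the function field of a smooth affine curve over a field of type (F) in the sense of Serre, and $V$ is given by the closed points of the curve \cite[Conjecture 5.2]{R1};

\vskip1mm

\noindent (A) $K$ is finitely generated and $V$ is {\it divisorial}, i.e. is given by the prime divisors of a normal model of $K$ of finite type over $\Z$ \cite[Conjecture 5.7]{RR1}.

\vskip2mm

\noindent They also expect the global-to-local map in Galois cohomology to have finite fibers (the Properness Conjecture). In case (A), they further expect an absolutely almost simple group to have finite {\it genus}, i.e. to share its isomorphism classes of maximal tori with only finitely many inner forms.

The conjecture in case (A) is known for inner forms of type $\mathsf{A}$ and, in characteristic 0, for tori (see \cite{RR1}, \cite{RR2}). For other groups, the first open case is that of the function field of a curve over a number field. There it has been established for spinor groups, certain unitary groups and type $\mathsf{G}_2$ in \cite{CRR1}, for groups of type $\mathsf{F}_4$ split by a quadratic extension in \cite{CRR2}, and for quaternionic skew-hermitian forms in \cite{R2}. Similar results are available in case (G). These proofs classify the groups by cohomological invariants and then use the finiteness of unramified cohomology, as in \cite{R1}. No such classification is available for the types $\mathsf{E}_6$, $\mathsf{E}_7$, $\mathsf{E}_8$, and in \cite{R2} these types are left open even for groups split by a quadratic extension.

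In this paper we use geometry in place of invariants, which lets us treat all types at once. We link the finiteness problem to the following conjecture of Colliot-Th\'el\`ene (see \cite{CT} and \cite[Ch. 14]{CTSk}).

\vskip2mm

\noindent (CT) {\it The rational points of a smooth projective rationally connected variety over a number field are dense in its Brauer--Manin set.}

\begin{thm}\label{T-A}
Assume {\rm (CT)}. Let $K$ be the function field of a curve over a number field, $V$ a divisorial set of places of $K$, and $G$ a connected reductive $K$-group. Then:

\noindent {\rm (a)} $G$ has only finitely many $K$-forms with good reduction at all $v \in V$;

\noindent {\rm (b)} the map $H^1(K,G) \to \prod_{v \in V} H^1(K_v,G)$ has finite fibers;

\noindent {\rm (c)} if $G$ is absolutely almost simple, then its genus is finite.
\end{thm}

We call a field $k$ of characteristic 0 {\it pseudo $S$-closed} if there is a finite, possibly empty, set $S$ of embeddings of $k$ into local fields $k_v$ with the following property: a smooth geometrically integral $k$-variety that has a $k_v$-point for each $v \in S$ has a $k$-point. Examples of type (F) include $\R$, the $p$-adic fields, the pseudofinite fields of characteristic 0, and generic intersections of finitely many real and $p$-adic closures of $\Q$ (cf. \cite{Ja}). For such fields no conjecture is needed.

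\begin{thm}\label{T-G}
Let $k$ be a pseudo $S$-closed field of type {\rm (F)}. Let $K$ be the function field of a smooth geometrically integral affine curve over $k$, and let $V$ be given by its closed points. Then assertions {\rm (a)} and {\rm (b)} of Theorem {\rm \ref{T-A}} hold for every connected reductive $K$-group.
\end{thm}

The main geometric result is also unconditional. Let $E$ and $E'$ be torsors under a simply connected almost simple group on a projective orbifold curve. Let $Y(E,E')$ be the variety of rational isomorphisms between them whose poles are of the smallest possible type and move in a given affine linear system of degree $d$ (precise definitions are in \S\ref{S-2}).

\begin{thm}\label{T-RC}
Let $k$ be algebraically closed of characteristic $0$, and fix $E$. There is an integer $d_0$ with the following property. If $d \geq d_0$, then $Y(E,E')$ is smooth, irreducible and rationally connected for a general $E'$ in the component of the moduli stack that contains $E$.
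\end{thm}

\noindent {\bf Remark 1.4.} Conjecture (CT) is open, so Theorem \ref{T-A} is a conditional result. We do not settle case (G) for arbitrary fields of type (F), and we do not treat positive characteristic.

\vskip2mm

The closest precedent for Theorem \ref{T-RC} is the theorem of de Jong, He and Starr \cite{dJHS} on sections of fibrations in projective homogeneous varieties. Such sections detect whether a group is isotropic. To compare two anisotropic groups one needs sections of the torsors themselves. Our proof uses the smoothing of combs from \cite{GHS}, and our arguments for the irreducibility of fibers follow ideas of Koll\'ar \cite{Ko}. The use of Hecke modifications goes back to \cite{DS} and \cite{He}, and the orbifold description of ramified torsors to \cite{BS}. We do not compute the Brauer--Manin obstruction on our varieties. Instead we bound their Brauer groups uniformly, and use Ramsey's theorem to find, among infinitely many torsors, two for which the obstruction vanishes.

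The paper is organized as follows. We set up notation in \S\ref{S-2} and prove Theorem \ref{T-RC} in \S\ref{S-3}. The Brauer--Manin obstruction is treated in \S\ref{S-4}, and the local questions in \S\ref{S-5}. Theorems \ref{T-A} and \ref{T-G} are proved in \S\ref{S-6}.

\vskip3mm

\noindent {\bf Notations and conventions.} Fields have characteristic 0, except for the residue fields in \S\ref{S-5}. A smooth variety is called rationally connected if it is geometrically integral and has a rationally connected smooth compactification; $\Brn$ denotes the Brauer group of such a compactification. We use two consequences of \cite{GHS}. First, a variety fibered over a rationally connected base with rationally connected generic fiber is rationally connected. Second, the base of a maximal rationally connected fibration is not uniruled. The smallest Harder--Narasimhan slope of a vector bundle is denoted by $\mu_{\min}$.

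\section{Torsors on orbifold curves and their modifications}\label{S-2}

\subsection{The moduli stack}\label{S-2.1}
Let $C$ be a smooth projective geometrically integral curve of genus $g_C$ over a field $k$, and set $K = k(C)$. Let $G_0$ be a split simply connected almost simple $k$-group with Lie algebra $\fg$ and Coxeter number $h$. We fix a finite $k$-subgroup $\Phi \subset \mathrm{Aut}(G_0)$ and a $\Phi$-torsor $\tau$ over $K$. We also fix a finite Galois extension $K'/K$, with group $\Gamma$, over which $\Phi$ is constant and $\tau$ is trivial.

Let $C'$ be the normalization of $C$ in $K'$, and let $\cC = [C'/\Gamma]$. Let $\Sigma \subset C$ be a nonempty reduced divisor containing the branch locus. The torsor $\tau$ extends to $\cC$, and twisting $G_0$ by it gives a semisimple group scheme $\cG$ on $\cC$.

By a {\it bundle} we mean a $\cG$-torsor $E$ on $\cC$. We call it semistable if its pullback to $C'$ is semistable. We write $\fg_E$ for the direct image on $C$ of its adjoint bundle. Bundles form a smooth algebraic stack, with tangent space $H^1(C,\fg_E)$ at $E$.

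Let $\kappa$ be the sum of the positive coroots. We call a component of this stack {\it regular} if there are at least $h$ geometric points of $\Sigma$ at which the inertia group acts on its bundles through a conjugate of $\kappa(\mu_{2h})$, with image equal to that conjugate.

\begin{lemma}\label{L-Bun}
Suppose $k$ is algebraically closed. The stack of bundles has finitely many components. Let $\cM$ be the component of a bundle $E$.

\noindent {\rm (a)} For $n \geq 1$, let $\cM_n$ be the stack of bundles identified with $E$ over the preimage of $n\Sigma$ in $\cC$. Then $\cM_n$ is connected and simply connected. The map $\cM_n \to \cM$ is a torsor under a connected linear group with Lie algebra $\fg_E/\fg_E(-n\Sigma)$.

\noindent {\rm (b)} There is a quasi-compact open substack $\cM^{\circ} \subset \cM$ that contains the semistable locus and whose complement has codimension $\geq 2$.

\noindent {\rm (c)} If $\cM$ is regular, then its semistable locus is nonempty.
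\end{lemma}

\begin{proof}
The restriction of a bundle to the residual gerbes over $\Sigma$ has finitely many possible types. The type is locally constant in families and determines the restriction to $n\Sigma$. The automorphism group of $E|_{n\Sigma}$ is an extension, by a unipotent group, of a product of fixed groups of finite order automorphisms of $G_0$. These fixed groups are connected by \cite[Theorem 8.1]{St}.

So, for the first assertion and for (a), it is enough to show that $\cM_n$ is connected and simply connected. We may take $k = \C$ and divide by the unipotent group, thus considering bundles framed along the residual gerbes. Since $G_0(\C)$ is $2$-connected, obstruction theory on the pair $(C,\Sigma)$ shows that all these framed bundles are isomorphic as $C^{\infty}$-bundles, and that the group of framed $C^{\infty}$-automorphisms is connected. As in \cite{AB}, the stack is the quotient by this group of an affine space of $\bar{\partial}$-operators, and (a) follows.

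An unstable bundle $E_1$ has a canonical parabolic reduction \cite{Be}, which descends from $C'$ to $\cC$ by uniqueness. Let $\mathfrak{p}$ be its Lie algebra bundle and $\mathfrak{q} = \mathrm{ad}(E_1)/\mathfrak{p}$, so that $\deg \mathfrak{q} < 0$. The stack of such reductions has dimension $-\chi(\mathfrak{p})$. Hence its image in $\cM$ has codimension at least
$$
-\chi(\mathfrak{q}) = -\deg \mathfrak{q} + (g_C-1)\,\mathrm{rk}\,\mathfrak{q} + \sum_{c \in \Sigma} \mathrm{age}_c(\mathfrak{q}).
$$
Here $\mathrm{age}_c$ is the sum of the exponents, taken in $[0,1)$, of the eigenvalues of inertia. The bundles for which $-\deg \mathfrak{q}$ is bounded form a bounded family \cite{HN}, and this gives (b).

A generator of $\kappa(\mu_{2h})$ is regular semisimple and acts on each root space by a nontrivial $h$-th root of unity. At a point with this inertia we therefore have $\mathrm{age}_c(\mathfrak{q}) \geq \mathrm{rk}\,\mathfrak{q}/h$. So $-\chi(\mathfrak{q}) > 0$ when $\cM$ is regular, which proves (c).
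\end{proof}

\subsection{Elementary modifications}
The coroot $\theta^{\vee}$ of the highest root defines a grading $\fg = \bigoplus_{|i| \leq 2} \fg_i$ with $\dim \fg_2 = 1$. The orbit $Z \subset \mathbb{P}(\fg)$ of the line $\fg_2$ is a projective homogeneous variety of dimension $\delta = \dim \fg_1 + 1$. It spans $\fg$ and is stable under $\mathrm{Aut}(G_0)$. A bundle $E$ thus defines a twisted form $Z_E \subset \mathbb{P}(\fg_E)$ over $C \setminus \Sigma$.

Let $D$ be an effective divisor disjoint from $\Sigma$. An {\it elementary modification} of $E$ along $D$ is a bundle $E'$ with an isomorphism $g \colon E' \to E$ outside $D$ of the following form: \'etale locally near $D$, in suitable trivializations, $g = \theta^{\vee}(t)^{-1}$ for a local equation $t$ of $D$. This notion makes sense in families, and it is symmetric in $E$ and $E'$. We view $\fg_{E'}$ inside $\fg_E \otimes K$, so that locally $\fg_{E'} = \bigoplus t^{-i}\fg_i \otimes \cO$.

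The stabilizer of a modification in $G_0(\cO)$ has Lie algebra $(\fg_{\geq 0} + t\fg_{-1} + t^2\fg_{-2}) \otimes \cO$. Accordingly, the modifications form a variety $\cP_D(E)$ that is a torsor under a vector bundle of rank $\deg D$ over the Weil restriction $\mathrm{R}_{D/k}(Z_E|_D)$. The projection records the {\it leading line} $\fg_2$, which we denote by $\ell_p$ at a point $p \in D$. In particular, $\cP_D(E)$ is geometrically irreducible, and it is smooth over the parameter space of the pairs $(E,D)$.

A computation in $\mathrm{SL}_2$ shows the following. If $a$ generates a local section of $Z_E$, then $\exp(a/t)$ is an elementary modification with leading line $[a]$. If $D$ is a rational point, the modifications $\exp(ua/t)$ with $u \in k^{\times}$ are distinct. They are therefore dense in the affine line of all modifications with this leading line.

Now let $D$ be reduced. Let $\cP_D^e(E)$ be the variety of chains $E = E_0, \ldots, E_e$ of successive elementary modifications along $D$. At such a chain, the differential of the map that takes a chain to $E_e$ has cokernel
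\begin{equation}\label{E-coker}
H^1(C, \fg_{E_0} + \cdots + \fg_{E_e}).
\end{equation}
Indeed, a covector $u \in H^0(\fg_{E_e}^* \otimes \omega_C)$ annihilates the deformations of the last step exactly when it is regular on $\fg_{E_{e-1}}$. In that case its pullback agrees with the pullback of $u$ viewed as a covector at $E_{e-1}$, and we continue by induction. The same holds for $\cM_n$ after twisting by $-n\Sigma$.

\begin{lemma}\label{L-Dom}
Suppose $k$ is algebraically closed, and let $n \geq 1$.

\noindent {\rm (a)} If $D$ is reduced of sufficiently large degree, then $\cP_D(E) \to \cM_n$ is dominant. The bound on the degree is uniform for $E$ in a bounded family.

\noindent {\rm (b)} There is a reduced divisor $D_1$ such that $\cP_D(E) \to \cM_n$ has geometrically irreducible generic fiber for every reduced $D \geq D_1$.
\end{lemma}

\begin{proof}
(a) By (\ref{E-coker}), it is enough to choose the $\ell_p$ so that no nonzero section of $\fg_E^* \otimes \omega_C(n\Sigma)$ vanishes on all of them. The dimension of the space of sections is bounded, and so is the number of zeros of a nonzero section. Since $Z$ spans $\fg$, we can cut this space down to zero one dimension at a time.

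(b) When the map is dominant, let $Q_D \to \cM_n$ be the normalization of $\cM_n$ in $\cP_D(E)$. It is finite and irreducible, and we need its degree to be 1. Choose $D_1$ for which the degree is minimal.

Let $D'$ be reduced and disjoint from $D_1$. Let $p_1, p_2 \colon \cH' \to \cM_n$ be the stack of elementary modifications along $D'$. Both projections are smooth with irreducible fibers, and $\cP_{D_1+D'}(E) = \cP_{D_1}(E) \times_{p_1} \cH'$. Hence $p_1^*Q_{D_1}$ is the normalization of $\cH'$ in $\cP_{D_1+D'}(E)$. It maps onto $p_2^*Q_{D_1+D'}$, which is normal and irreducible. By minimality, this map is an isomorphism.

Suppose $Q_{D_1}$ is not \'etale over some point $E_1$. Then $Q_{D_1+D'}$ is not \'etale over any point in the image of $\cP_{D'}(E_1)$. By (a), this image is dense for large $D'$, which is absurd. So $Q_{D_1}$ is \'etale, and it has degree 1 by Lemma \ref{L-Bun}(a). The same then holds for every $Q_{D_1+D'}$.
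\end{proof}

\begin{lemma}\label{L-Chain}
Let $D$ be reduced. Suppose that $\cG$ is split over $D$, and that $E$ and $E'$ are trivial over $D$ and isomorphic outside $D$. Then for all sufficiently large $e$ there is a $k$-rational chain in $\cP^e_D(E)$ that ends at $E'$ and at which the map to the stack of bundles is smooth. Moreover, the $k$-points of $\cP^e_D(E)$ are Zariski-dense for every $e$.
\end{lemma}

\begin{proof}
Let $l$ be the residue field of a point of $D$. Join two points of $G_0(l(\!(t)\!))/G_0(l[\![t]\!])$ if they differ by an elementary modification. This graph is connected, because $G_0(l[\![t]\!])$ and $\theta^{\vee}(t)$ generate $G_0(l(\!(t)\!))$ by the affine Bruhat decomposition. The root subgroup of $\theta$ provides a triangle through each vertex. So two given vertices are joined by walks of every sufficiently large length that pass through any prescribed finite set of vertices.

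We prescribe finitely many $G_0(l)$-translates of the vertex $\kappa(t)^m$. Since the conjugates of the root spaces span $\fg$, we can arrange that $\sum \fg_{E_j} \supset \fg_E(mD)$. For large $m$ the group (\ref{E-coker}) then vanishes. The last assertion holds because each step is parametrized by a $k$-rational variety.
\end{proof}

\subsection{Moving poles}
Fix a reduced divisor $D_0$ of degree $d$ disjoint from $\Sigma$, and set
$$
\A = \{ f \in H^0(C,\cO(D_0)) \mid f|_{\Sigma} = 1 \}, \qquad D_f = D_0 + \mathrm{div}(f).
$$
Thus $\A$ is an affine space, and every $D_f$ is disjoint from $\Sigma$. Let $\cH \to \cM \times \cM$ be the stack of pairs consisting of $f \in \A$ and an elementary modification along $D_f$. We write $\cP(E)$ for its fiber over $E$ under the first projection, and $Y(E,E')$ for its fiber over $(E,E')$. The latter is the variety that appears in Theorem \ref{T-RC}. For chains of $e$ such steps, each with its own $f$, we write $\cH^e$, $\cP^e(E)$ and $Y^e(E,E')$.

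\section{Proof of Theorem \ref{T-RC}}\label{S-3}

In this section $k$ is algebraically closed, and we may assume that it is uncountable. We will construct rational subvarieties of $Y(E,E')$ from root subgroups of the generic fiber of $\mathrm{Aut}(E)$, and then show that there are enough of them.

\subsection{Families of root subbundles}
Let $\cZ \to C$ be a resolution of the closure of $Z_E$ in $\mathbb{P}(\fg_E)$ that does not alter $Z_E$. A section $\sigma$ of $\cZ$ lies in the smooth locus of $\cZ \to C$, and it determines a line subbundle $N \subset \fg_E$. We write $T_{\sigma} = \sigma^*T_{\cZ/C}$. Sections exist by \cite{GHS}. We fix one, $\sigma_0$, with line bundle $N_0$.

For $c \in \Sigma$, consider the formal sections at $c$ that meet the same component of the fiber as $\sigma_0$. They are Zariski-dense in the generic fiber, so their lines span $\fg_E$ generically. We may therefore fix $n \geq 1$ with the following property: for each $c \in \Sigma$, the lines of $\dim \fg$ such sections with general $n$-jets generate a lattice containing $\fg_E(-nc)$. We also fix an integer
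$$
b > \max(n, \ \deg N_0 + \deg \Sigma + 2g_C).
$$

Two general points $z, z' \in Z$ generate a copy of $\mathfrak{sl}_2$, whose nilpotent lines form a conic $Q \subset Z$. We call these conics {\it standard}. Since $G_0$ has an open orbit on $Z \times Z$, the normal bundle of $Q$ is ample. Also $\deg T_Z|_Q = \dim \fg_1 + 2 = \delta + 1$. Finally, $[\fg_1,\fg_{-2}] = \fg_{-1}$, so the tangent lines of the standard conics through $z$ span $T_zZ$.

\begin{lemma}\label{L-Sections}
There is a constant $\gamma$ with the following property. Let $D$ be a reduced divisor of sufficiently large degree $d$ disjoint from $\Sigma$, and let $\ell_p \in \cZ_p$, for $p \in D$, be general points. Then the scheme of sections through all the $\ell_p$ has a nonempty smooth irreducible open subset $\cN$ such that:

\noindent {\rm (i)} for $\sigma \in \cN$, the bundle $\cV = T_{\sigma}(-D)$ has degree $\leq \gamma$, and $H^1(\cV(-A)) = 0$ for all divisors $A$ of degree $\leq b$;

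\noindent {\rm (ii)} $d + b - \deg N_0 \leq -\deg N \leq \frac{2\delta}{\delta+1}\,d + \gamma$;

\noindent {\rm (iii)} the sections in $\cN$ meet the same components over $\Sigma$ as $\sigma_0$;

\noindent {\rm (iv)} the evaluation map $\cN \times (C \setminus D) \to \cZ$ is smooth with irreducible general fiber;

\noindent {\rm (v)} for any dense open subsets $\cN' \subset \cN$ and $C^0 \subset C$, the image of $\cN' \times C^0$ meets every prime divisor of $\cZ$ that dominates $C$.
\end{lemma}

\begin{proof}
Let $\gamma_0 = h^1(T_{\sigma_0})$. Write $d + b + g_C = m + j$, with $j$ as large as possible subject to $m \geq \delta j + \gamma_0$. Then $m = \frac{\delta}{\delta+1}d + O(1)$ and $2m \geq d+b$. Let $A''$ be a sum of $j$ general points, so that $h^1(T_{\sigma_0}(-A'')) \leq m$. Attach general standard conics to $\sigma_0$ in the fibers over $m$ further general points, whose sum we call $A'$.

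The normal bundle of this comb is ample on each conic. On $\sigma_0$, it is the bundle $\mathcal{F}$ obtained from $T_{\sigma_0}$ by allowing a simple pole at each node in the direction of the conic (cf. \cite[\S2]{GHS}). These directions are general in a spanning set, so each pole lowers $h^1$ by one as long as it is positive. Thus $H^1(\mathcal{F}(-A'')) = 0$.

As $j > g_C$, the normal bundle of the comb is globally generated and has no $H^1$. So the comb has a one-parameter smoothing with smooth total space. This total space is the blow-up of a constant family of curves at the points of $A'$ in the special fiber. The strict transform of $A'$ meets each conic once, away from the node. By semicontinuity, a general smoothing $\sigma$ satisfies $H^1(T_{\sigma}(-A'-A'')) = 0$.

Every divisor class of degree $\geq g_C$ is effective, so $H^1(T_{\sigma}(-A)) = 0$ whenever $\deg A \leq d+b$. Moreover
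$$
\deg T_{\sigma} = \deg T_{\sigma_0} + (\delta+1)m, \qquad \deg N = \deg N_0 - 2m.
$$
Since $H^1(T_{\sigma}(-D)) = 0$, we can deform $\sigma$ so that it passes through general points $\ell_p$. This gives an irreducible open family $\cN^-$ of sections through the $\ell_p$ that satisfies (i)--(iii).

Now attach to a section $\sigma^- \in \cN^-$ one more standard conic, over a point $c \notin D \cup \Sigma$. These combs form an irreducible family of unobstructed, smoothable stable maps through the $\ell_p$. They therefore lie in a single component of the moduli space. Let $\cN$ be a small enough open set of sections in this component. Properties (i)--(iii) persist after enlarging $\gamma$, and (i) shows that the evaluation map is smooth.

For fixed $\sigma^-$, a general point $z \in \cZ_c$ lies on a unique standard conic through $\sigma^-(c)$. This gives a rational section of the evaluation map, with values in the smooth locus of the space of one-pointed stable maps. So the generic fiber is geometrically irreducible, which proves (iv).

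For (v), let $\Delta$ be the prime divisor. Choose a general $c \in C^0$, and choose $\sigma^-$ with $\sigma^-(c) \notin \Delta$. The conic has ample normal bundle, so it meets $\Delta$, and it does so in isolated points. Hence all nearby sections meet $\Delta$ over $C^0$.
\end{proof}

\subsection{Rational subvarieties}
Let $y = (f,g) \in Y = Y(E,E')$ be a point for which $D = D_f$ is reduced. A tangent vector at $y$ is described by the pair $(\chi,\psi) = (\dot{f}/f, \ \dot{g}g^{-1})$. Thus $T_yY = H^0(\cT)$ for the following vector bundle $\cT \subset K \oplus (\fg_E \otimes K)$. Outside $D$, it equals $\cO(-\Sigma) \oplus \fg_E$. At a point $p \in D$, where $g = \theta^{\vee}(t)^{-1}$, it is generated by $\cO \oplus (\fg_E + \fg_{E'})$ and $t^{-1}(1,-\eta)$, with $\eta = d\theta^{\vee}(1)$. Projection to $\psi$ gives an exact sequence
\begin{equation}\label{E-flat}
0 \to \cO(-\Sigma) \to \cT \to \cT^{\flat} \to 0, \qquad \cT^{\flat}_p = \big(t^{-2}\fg_2 + t^{-1}[\fg,\fg_2] + \fg\big) \otimes \cO,
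\end{equation}
because $[\fg,\fg_2] = \fg_2 + \fg_1 + k\eta$.

Let $N$ be the line bundle of a section of $\cZ$. Suppose that $y$ is the modification $\exp(\xi)$ for a nowhere vanishing $\xi \in H^0(N(D)|_D)$. Lifting $\xi$ locally, we set
$$
V_N = \{ (\chi,\psi) \mid \chi \in \cO(D-\Sigma), \ \ \psi + \chi\xi \in N(D) \}.
$$
At $p \in D$, where $\xi = a/t$, this sheaf has the basis $(1,0)$, $(1/t,-a/t^2)$. The second vector is tangent to the deformation $\exp(a/(t+\varepsilon))$. So $V_N$ is a subbundle of $\cT$, and (\ref{E-flat}) induces an exact sequence
\begin{equation}\label{E-VN}
0 \to \cO(-\Sigma) \to V_N \to N(2D) \to 0.
\end{equation}
Up to sign, its class is the image of $1/\xi$ under the boundary map
\begin{equation}\label{E-bdry}
H^0(N^{-1}(-D)|_D) \to H^1(N^{-1}(-2D-\Sigma)).
\end{equation}

The formula
\begin{equation}\label{E-flow}
(\chi,\psi) \mapsto \Big( f\cdot(1+\chi), \ \exp\Big(\frac{\psi}{1+\chi}\Big)\, g \Big)
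\end{equation}
defines a rational map $H^0(V_N) \dashrightarrow Y$. Indeed,
$$
\xi + \frac{\psi}{1+\chi} = \frac{\xi + (\psi + \chi\xi)}{1+\chi}
$$
has polar divisor exactly $D_{f(1+\chi)}$ for $(\chi,\psi)$ in a neighborhood of 0. The map (\ref{E-flow}) is regular at 0 and sends 0 to $y$. Its differential there is the inclusion $H^0(V_N) \subset H^0(\cT)$.

Let $\cT_n \subset \cT$ be the subsheaf defined by requiring $\psi \in \fg_E(-n\Sigma)$ near $\Sigma$.

\begin{prop}\label{P-Span}
If $d$ is sufficiently large and $y \in \cP(E)$ is very general, then the span of the subspaces $H^0(V_N)$ contains $H^0(\cT_n)$.
\end{prop}

\begin{proof}
{\it Step 1: positivity.} Take general $f$ and $\ell_p$, and let $\cN$ be as in Lemma \ref{L-Sections}. For fixed $N \in \cN$, the modifications $\exp(\xi)$ are dense among those with leading lines $\ell_p$. By (ii) and the choice of $b$, we have $H^1(N^{-1}(-D-\Sigma)) = 0$, so (\ref{E-bdry}) is surjective. Hence (\ref{E-VN}) is a general extension when $\xi$ is general.

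By (ii) again, $\deg V_N \geq \frac{2d}{\delta+1} - \gamma - \deg \Sigma$, which is large. Take a direct sum of two line bundles whose degrees differ by at most 1 and whose product is $\det V_N$. It contains $\cO(-\Sigma)$ as a subbundle, so it occurs as an extension (\ref{E-VN}). By semicontinuity, $\mu_{\min}(V_N) \geq \frac{1}{2}\deg V_N - 1$ for general $\xi$.

We now fix a general $y$ with these leading lines. After shrinking $\cN$, the bundle $V_N \subset \cT$ is defined for all $N \in \cN$ and satisfies $\mu_{\min}(V_N) > \gamma + 2g_C$. By (i), $\cV$ is globally generated, and the kernel of $H^0(\cV) \otimes \cO \to \cV$ has $\mu_{\min} \geq -\gamma$. Consequently
\begin{equation}\label{E-pos}
\Hom(V_N,\omega_C) = 0, \qquad H^0(\cV) \otimes H^0(V_N) \to H^0(\cV \otimes V_N) \ \text{ is surjective.}
\end{equation}

\vskip1mm

{\it Step 2: splittings.} Let $\lambda$ be a linear form on $H^0(\cT)$ that vanishes on $H^0(V_N)$ for all $N \in \cN$. By Serre duality, $\lambda$ is the class of an extension
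$$
0 \to \omega_C \to \widetilde{\cT} \to \cT \to 0
$$
that splits over every $V_N$. By (\ref{E-pos}), the splitting $s_N \colon V_N \to \widetilde{\cT}$ is unique, and so it depends algebraically on $N$. We must show that the extension splits over $\cT_n$.

Let $x \in H^0(\cV) = T_N\cN$. Differentiating the subbundles $V_N$ and $s_N(V_N)$ along $x$, we obtain a homomorphism $\partial_x \colon V_N \to \cT/V_N$ and a lift $\widetilde{\partial}_x \colon V_N \to \widetilde{\cT}/s_N(V_N)$ of it. At a general point $c \in C$, the value of $\partial_x$ depends only on $x(c)$. Since $\cV$ is globally generated and $\cT/V_N$ is locally free, the $\partial_x$ therefore come from a single homomorphism $\partial \colon \cV \otimes V_N \to \cT/V_N$.

The obstruction to lifting $\partial$ to $\widetilde{\cT}/s_N(V_N)$ is a linear form on $H^0(\cV \otimes V_N)$. It vanishes on each $x \otimes H^0(V_N)$, because $\widetilde{\partial}_x$ exists. So it is zero by (\ref{E-pos}), and a lift $\widetilde{\partial}$ exists. Using (\ref{E-pos}) once more, we find that $\widetilde{\partial}_x = \widetilde{\partial}(x \otimes -)$. In particular, $\widetilde{\partial}_x$ vanishes wherever $x$ does.

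This says that the map $(N,c) \mapsto s_N(V_N)_c$ has zero derivative along the fibers of the evaluation map. By Lemma \ref{L-Sections}(iv), it factors rationally through $\cZ$.

\vskip1mm

{\it Step 3: linearity.} Choose a dense open subset $C^0 \subset C \setminus (D \cup \Sigma)$, together with a trivialization of $\omega_C$ and a splitting of $\widetilde{\cT}$ over it. Over $C^0$, the map $s_N$ is given by a linear form on $V_N = \cO \oplus N$. By Step 2, its two components are pulled back from a rational function on $\cZ$ and from a rational section of $\cO(1)$.

These pullbacks are regular on $\cN \times C^0$. By (iv) and (v), the function and the section have no poles on the generic fiber $\cZ_K$. So the function lies in $K$, and by the Borel--Weil theorem the section is a linear form on $\fg_E \otimes K$. We obtain a $K$-linear splitting $s \colon \cT \otimes K \to \widetilde{\cT} \otimes K$ that restricts to $s_N$ for every $N \in \cN$. It is regular on the subsheaf $\sum_N V_N$.

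\vskip1mm

{\it Step 4: the subsheaf $\sum_N V_N$ contains $\cT_n$.} It contains $\cO(-\Sigma)$, so we need only consider $\sum_N N(2D) \subset \cT^{\flat}$. At a point $c \notin D \cup \Sigma$, the line $N_c$ is general in $Z$, and $Z$ spans $\fg$. At a point of $\Sigma$, the claim follows from (i), (iii) and the choice of $n$.

At $p \in D$, the fiber of $\cT^{\flat}$ is
$$
\fg_2 \ \oplus \ [\fg,\fg_2]/\fg_2 \ \oplus \ \fg/[\fg,\fg_2].
$$
In it, $N(2D)$ is spanned by $(1, v, \mathrm{II}(v,v))$. Here $v$ is the derivative of $N$ at $p$, and $\mathrm{II}$ is the second fundamental form of $Z$, suitably normalized. By (i), the vector $v$ is general. So it remains to see that $\mathrm{II}$ is surjective, i.e. that $[\fg,[\fg,\fg_2]] = \fg$.

The left side contains $[\fg,\eta] = \sum_{i \neq 0}\fg_i$, as well as $[\fg_{-1},\fg_1]$ and $[\fg_{-2},\fg_2]$. The sum of these subspaces is a nonzero ideal, hence equals $\fg$. Therefore $s$ splits the extension over $\cT_n$, and $\lambda$ vanishes on $H^0(\cT_n)$.
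\end{proof}

\noindent {\it Proof of Theorem \ref{T-RC}.} Let $D_1$ be as in Lemma \ref{L-Dom}(b). If $d$ is large, some $D_f$ is reduced and contains $D_1$. Then $\cP_{D_f}(E) \subset \cP(E)$ dominates the normalization of $\cM_n$ in $\cP(E)$, which must therefore have degree 1. So $\cP(E) \to \cM_n$ has geometrically irreducible generic fiber.

It follows that for general $E'$, the variety $Y = Y(E,E')$ is smooth and irreducible. It also maps dominantly, with irreducible general fiber, to the fiber $J$ of $\cM_n \to \cM$ over $E'$. The variety $J$ is rational by Lemma \ref{L-Bun}(a), and the kernel of the differential of $Y \to J$ is $H^0(\cT_n)$.

Let $\pi \colon Y \dashrightarrow Y_0$ be the maximal rationally connected fibration. At a very general point $y$ it contracts the images of the maps (\ref{E-flow}). By Proposition \ref{P-Span}, $d\pi$ then vanishes on $H^0(\cT_n)$. So $\pi$ factors through $J$. Thus $Y_0$ is unirational, and since it is not uniruled, it is a point. All the lower bounds on $d$ that we used are independent of $D_0$. \hfill $\Box$

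\section{The Brauer--Manin obstruction for chains of modifications}\label{S-4}

Let $\cM$ be a geometric component that is defined over $k$. We choose $\cM^{\circ}$ over $k$, together with a $\GL_r$-torsor $M \to \cM^{\circ}$ whose total space is a smooth geometrically integral variety. By a generic or general pair of bundles, we mean one given by the generic point or a general point of $M \times M$.

By Lemma \ref{L-Dom}(a), and by Theorem \ref{T-RC} applied to the geometric generic point of $M$, we may and will take $\deg D_0$ so large that

\vskip1mm

\noindent $(*)$ {\it $\cP_{D_0}(E) \to \cM$ is dominant for all $E$ in $\cM^{\circ}$, and $Y(E,E')$ is smooth and rationally connected for the generic pair.}

\begin{lemma}\label{L-Chains}
Let $F$ be an extension of $k$.

\noindent {\rm (a)} For $E \in \cM(F)$, the variety $\cP^e(E)$ is smooth and rationally connected, and the map $\Br(F) \to \Br(\cP^e(E))$ is surjective.

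\noindent {\rm (b)} For the generic pair, $Y^e(E,E')$ is smooth and rationally connected for all $e \geq 1$.

\noindent {\rm (c)} There is an open substack of $\cH^3$ that is smooth over $\cM \times \cM$, with nonempty geometrically integral fibers over $\cM^{\circ} \times \cM^{\circ}$.
\end{lemma}

\begin{proof}
(a) The map $\cP^e(E) \to \cP^{e-1}(E) \times \A$ is smooth with geometrically integral fibers. Its generic fiber is a torsor under a vector bundle over a projective homogeneous variety. So every Brauer class on $\cP^e(E)$ comes from the function field of the base. Its residues on the base vanish because the fibers are geometrically integral. Both assertions now follow by induction on $e$.

(b) Since $\cH^e$ is smooth and irreducible, so is $Y^e(E,E')$. The map $Y^e(E,E') \to \cP^{e-1}(E)$ has rationally connected generic fiber by $(*)$, and we apply (a).

(c) Let $\Omega \subset \cM \times \cM$ be a dense open substack over which $\cH$ is smooth with geometrically integral fibers. Take the chains $E_0, \ldots, E_3$ with $(E_1,E_2) \in \Omega$. They form a stack that is smooth, with geometrically integral fibers, over an open substack of $\cH \times \cH$ (the two outer steps). By $(*)$, this open substack meets $\cP(E_0) \times \cP(E_3)$ whenever $E_0$ and $E_3$ lie in $\cM^{\circ}$.
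\end{proof}

For a smooth rationally connected variety $Y$ over a field $F$, with smooth compactification $Y^c$, we set
$$
B(Y) = H^2\big(F, \ \tau_{\geq 1}R\Gamma(Y^c_{\overline{F}},\mathbb{G}_m)\big).
$$
Write $\Lambda$ for the lattice $\mathrm{Pic}(Y^c_{\overline{F}})$. There are exact sequences
$$
\Br(F) \to \Brn(Y) \to B(Y) \to H^3(F,\mathbb{G}_m),
$$
$$
0 \to H^1(F,\Lambda) \to B(Y) \to H^0(F,\Br(Y^c_{\overline{F}})) \to H^2(F,\Lambda).
$$
We will use the following standard facts (cf. \cite{CTSk}). The group $B(Y)$ is a birational invariant. It is contravariant for morphisms and takes products to direct sums. It is finite, and its order remains bounded under all extensions of $F$. It does not change under regular extensions, since inflation is injective on $H^2(F,\Lambda) = H^1(F,\Lambda \otimes \Q/\Z)$. Finally, $B(Y) = \Brn(Y)/\Br(F)$ if $Y(F) \neq \varnothing$ or if $F$ is a number field.

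We set $B_e = B(Y^e(E,E'))$, where $(E,E')$ is the generic pair.

\begin{prop}\label{P-Bound}
The order of $B_e$ is bounded independently of $e$.
\end{prop}

\begin{proof}
Let $e > 3$ and $Y = Y^e(E,E')$. Pass to a regular extension $F$ of $k(M \times M)$ over which $Y$ has a point, so that $B_e = \Brn(Y)/\Br(F)$. Consider the map $\varphi \colon Y \to P = \cP^{e-3}(E)$. After a purely transcendental extension, its generic fiber is a base change of the generic $Y^3$. So the group $B$ of this fiber has bounded order, and it is enough to show that $B_e$ injects into it.

A class in the kernel has the form $\varphi^*\alpha$ with $\alpha \in \Br(F(P))$. Let $x \in P$ be a point of codimension 1. Since $E$ is generic, the map $P \to \cM$ that takes a chain to its last bundle is flat. It therefore sends $x$ into $\cM^{\circ}$. By Lemma \ref{L-Chains}(c), $\varphi$ is smooth along a nonempty geometrically integral open subset of the fiber over $x$. As $\varphi^*\alpha$ is unramified, the residue of $\alpha$ at $x$ vanishes. Hence $\alpha \in \Br(P)$, and $\alpha$ is constant by Lemma \ref{L-Chains}(a).
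\end{proof}

We say that $D_0$ is {\it split} over an extension $F$ of $k$ if $\cG$ is split over $(D_0)_F$ and every $\cG$-torsor over $(D_0)_F$ is trivial.

\begin{prop}\label{P-Ramsey}
Assume {\rm (CT)}. Let $k$ be a number field, and suppose that $D_0$ is split over $k$ and over all its completions. Let $E_1, E_2, \ldots$ be an infinite sequence in $\cM^{\circ}(k)$. Suppose that for every place $v$, all the $E_i$ become isomorphic outside $D_0$ over $k_v$. Then there are $i \neq j$ such that $E_i$ and $E_j$ are isomorphic over $K$.
\end{prop}

\begin{proof}
Choose $n$ such that $|B_e| \leq n$ for all $e$. By Ramsey's theorem, there is a finite set $I$ of indices with the following property: every coloring of the two-element subsets of $I$ with $n^n$ colors has a monochromatic subset of size $n+1$.

Let $i,j \in I$. By Lemma \ref{L-Chains}(c) and the Lang--Weil estimates, $Y^3(E_i,E_j)$ has $k_v$-points for almost all $v$. We apply Lemma \ref{L-Chain} at the remaining places, and we also use it to lengthen chains. This gives an integer $e_1$ such that each $Y^{e_1}(E_i,E_j)$ has points over all the $k_v$, and each $Y^{e_1}(E_i,E_i)$ has a $k$-point. Set $e = e_1 + 4$.

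Let $P_i = \cP^2(E_i) \times_{\cM} M$. By $(*)$, the map $P_i \to M$ has geometrically irreducible generic fiber. The variety $P_i$ is smooth and rationally connected. It has a $k$-point by Lemma \ref{L-Chain}, so its $k$-points are Zariski-dense by (CT).

Let $W_{ij}$ be the pullback of $\cH^{ne}$ to a dense open subset of $P_i \times P_j$ over which this pullback is smooth with geometrically integral fibers. Then $W_{ij}$ is smooth and rationally connected, and a $k$-point of it gives an isomorphism between $E_i$ and $E_j$ over $K$. The field $k(P_i \times P_j)$ is a regular extension of $k(M \times M)$. So restriction to the generic fiber defines a homomorphism $\Brn(W_{ij}) \to B_{ne}$, which we write as $\beta \mapsto \bar{\beta}$. Similarly, concatenating $n$ chains of length $e$ over the generic point of $M^{n+1}$ gives homomorphisms $\iota_1, \ldots, \iota_n \colon B_{ne} \to B_e$.

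Now choose points $x_{i,t} \in P_i(k)$ in general position, for $i \in I$ and $0 \leq t \leq n$. Let $E_{i,t}$ be the last bundle of the chain $x_{i,t}$, and for $t \geq 1$ set
$$
Y_{ij,t} = Y^e(E_{i,t-1},E_{j,t}).
$$
By spreading out finitely many classes and identities from the generic points, we may assume the following.

\vskip1mm

\noindent (1) Each $Y_{ij,t}$ is smooth and rationally connected, and there is a specialization map
$$
\mathrm{sp} \colon B_e \to B(Y_{ij,t}) = \Brn(Y_{ij,t})/\Br(k).
$$

\noindent (2) For any $i_0, \ldots, i_n \in I$, concatenation defines a morphism $\prod_{t=1}^n Y_{i_{t-1}i_t,t} \to W_{i_0i_n}$. It pulls back each $\beta \in \Brn(W_{i_0i_n})$ to $\sum_t \mathrm{sp}(\iota_t\bar{\beta})$, modulo $\Br(k)$.

\vskip1mm

By the choice of $e$, each $Y_{ij,t}$ has points over all the $k_v$, and each $Y_{ii,t}$ has a $k$-point. Fix a family of local points on each $Y_{ij,t}$, taking one that comes from a $k$-point when $i = j$. Through $\mathrm{sp}$ and the Brauer--Manin pairing, this family defines a character $\epsilon_{ij,t}$ of $B_e$. By reciprocity, $\epsilon_{ii,t} = 0$.

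Color each pair $i < j$ by $(\epsilon_{ij,1}, \ldots, \epsilon_{ij,n})$. Let $I' \subset I$ be a monochromatic subset of size $n+1$, with color $(\epsilon_1, \ldots, \epsilon_n)$. The $n$ characters $\epsilon_t \circ \iota_t$ of $B_{ne}$ lie in a group of order $\leq n$. So two of their $n+1$ partial sums coincide, and $\sum_{t \in T} \epsilon_t \circ \iota_t = 0$ for some nonempty set $T$.

Choose $i_0 \leq i_1 \leq \cdots \leq i_n$ in $I'$ so that $i_{t-1} < i_t$ exactly when $t \in T$. By (2), the concatenated local points of $W_{i_0i_n}$ pair with each $\beta$ to give $\sum_{t \in T} \epsilon_t(\iota_t\bar{\beta}) = 0$. Thus a smooth compactification of $W_{i_0i_n}$ has a nonempty Brauer--Manin set, and this set is open. By (CT), $W_{i_0i_n}$ has a $k$-point. Since $i_0 < i_n$, we are done.
\end{proof}

\section{Bundles over local fields}\label{S-5}

In this section we provide the local hypothesis of Proposition \ref{P-Ramsey}.

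\begin{prop}\label{P-Local}
Let $F \supset k$ be a local field over which $D_0$ is split. Then the restrictions to $\cC_F \setminus D_0$ of the semistable bundles over $F$ fall into finitely many isomorphism classes.
\end{prop}

\begin{proof}
Apply Lemma \ref{L-Chain} with $E' = E$, and then the implicit function theorem. This shows that in any family of bundles, the isomorphism class outside $D_0$ is locally constant on $F$-points. So it suffices to prove that any sequence of semistable bundles has a subsequence that converges in some family. We use a convexity argument in the style of Kempf and Ness.

By \cite{Ram}, the stack of semistable $G_0$-bundles on $C'_F$ has a presentation $[X/\GL_r]$ in which $X$ has a projective good quotient. We construct $X$ from a faithful representation of $G_0 \rtimes \Phi$ and a $\Gamma$-linearized ample line bundle, so that $\GL_r \times \Gamma$ acts on $X$. A semistable bundle on $\cC_F$ is then given by a point $x \in X(F)$ and a homomorphism $\rho \colon \Gamma \to \GL_r(F)$ whose graph fixes $x$.

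Let $(x_i,\rho_i)$ be a sequence of such pairs. We may assume that the images of the $x_i$ in the good quotient converge. Restricting to a $\Gamma$-stable affine neighborhood of the limit, we may assume that $X$ is affine. We embed it equivariantly as a closed subvariety of a sum $W$ of modules of the form $(F^r)^{\otimes a} \otimes ((F^r)^*)^{\otimes a'} \otimes F[\Gamma]$. Every $\GL_r$-invariant polynomial is then bounded on the $x_i$.

We claim that, for a subsequence, there are a finite Galois extension $L/F$ and elements $g_i \in \GL_r(L)$ such that the $g_ix_i$ are bounded. Let $F^*$ be a nonprincipal ultrapower of $F$, and let $\mathfrak{o}$ be the valuation ring of bounded elements in its algebraic closure. The point $x = (x_i)$ has invariants in $\mathfrak{o}$. Consider the closure of its orbit in $W_{\mathfrak{o}}$. The Reynolds operator shows that $\mathfrak{o}$ is a direct summand of the coordinate ring of this closure, so its special fiber is nonempty. Since the closure is integral and flat, its $\mathfrak{o}$-points are Zariski-dense, and one of them lies in the orbit. As $F$ is of type (F), every finite extension of $F^*$ lies in some $L^*$, and the claim follows.

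Let $\mathcal{B}$ be the extended building, or the symmetric space, of norms on $L^r$, with standard point $\nu_0$. Each $\nu \in \mathcal{B}$ induces a norm on $W_L$. The function $\nu \mapsto |x_i|_{\nu}$ is convex, and it is invariant under the finite group $\mathrm{Gal}(L/F) \times \rho_i(\Gamma)$. Let $\nu_i$ be the circumcenter of the orbit of $g_i^{-1}\nu_0$ under this group. Then $\nu_i$ is a fixed point, and the numbers $|x_i|_{\nu_i}$ are bounded.

Galois-invariant norms lie within a bounded distance of $\GL_r(F)\nu_0$. So, after translating $(x_i,\rho_i)$ by $\GL_r(F)$, we may assume that the $\nu_i$ are bounded. Then the $x_i$ and the $\rho_i$ are bounded as well, and a subsequence converges.
\end{proof}

Now let $k$ be a number field, and suppose that $\cG$ is split over $D_0$. Let $S$ be a finite set of places containing the archimedean ones and those dividing $2|\Gamma|$. We take $S$ so large that $C$, $C'$, the action of $\Gamma$, and $\cG$ have good models over the $S$-integers. We also require that $\Sigma$ and $D_0$ extend to disjoint \'etale divisors, with $\cG$ split over the latter.

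\begin{prop}\label{P-Good}
Let $v \notin S$. Suppose that $E, E' \in \cM(k)$ extend over the generic point of the special fiber at $v$. Then they are isomorphic outside $D_0$ over $k_v$.
\end{prop}

\begin{proof}
On a regular two-dimensional scheme, a torsor under a reductive group extends uniquely across finitely many closed points \cite[Th\'eor\`eme 6.13]{CTS}. Applying this equivariantly on the model of $C'$, we extend $E$ and $E'$ to the model of $\cC$ over $\cO_v$. Let $\bar{E}$ and $\bar{E}'$ be their special fibers. They have the same types at $\Sigma$, because types are locally constant.

The isomorphisms between $\bar{E}$ and $\bar{E}'$ thus form a torsor over the special fiber of $C$. Its structure group is a smooth affine group scheme, which has connected fibers by \cite[Theorem 8.1]{St}. By Lang's theorem, this torsor has an integral point at every place. By Harder's theorem \cite{Ha}, it has a point over the function field. By strong approximation \cite{Pr}, it then has a section outside $D_0$.

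The proof of Lemma \ref{L-Chain} is valid over the residue field. It gives a chain from $\bar{E}$ to $\bar{E}'$ at which the map from $\cP^e_{D_0}(E)$ to the stack of bundles over $\cO_v$ is smooth. By Hensel's lemma, this chain lifts to a chain from $E$ to $E'$.
\end{proof}

\section{Proofs of Theorems \ref{T-A} and \ref{T-G}}\label{S-6}

We treat two cases together. In the {\it arithmetic case}, we assume (CT), and $\mathfrak{X}$ is a regular affine model, of finite type over $\Z$, of the function field $K$ of a curve over a number field. In the {\it geometric case}, $\mathfrak{X}$ is a smooth affine curve, with function field $K$, over a pseudo $S$-closed field of type (F). Both classes are stable under passing to open subschemes and to connected finite \'etale covers (in the geometric case, use Weil restriction).

In both cases, $\pi_1(\mathfrak{X})$ has finitely many open subgroups of each index. Also, $H^2(\mathfrak{X},\mu)$ is finite for every finite \'etale commutative group scheme $\mu$ whose order is invertible on $\mathfrak{X}$. For these facts, see \cite{HH}, \cite{RR2} and \cite[\S\S3, 5]{R1}.

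\begin{thm}\label{T-Image}
In both cases, the image of $H^1(\mathfrak{X},G) \to H^1(K,G)$ is finite for every reductive group scheme $G$ over $\mathfrak{X}$.
\end{thm}

\begin{proof}
We may shrink $\mathfrak{X}$ at will.

\vskip1mm

{\it Step 1: reduction to simply connected groups.} Let $T$ be the radical of $G$, and let $\mu$ be the kernel of the isogeny $G^{\rm sc} \times T \to G$. The map $H^1(\mathfrak{X},G) \to H^2(\mathfrak{X},\mu)$ has finitely many nonempty fibers. After twisting, each of them is the image of $H^1(\mathfrak{X},G^{\rm sc} \times T)$.

If $m$ annihilates $H^1(K,T)$, then the image of $H^1(\mathfrak{X},T)$ in $H^1(K,T)$ is a subquotient of $H^2(\mathfrak{X},T[m])$, hence is finite (cf. \cite[\S5]{R1}). The group $G^{\rm sc}$ is a product of Weil restrictions of absolutely almost simple groups. So we may assume that $G$ is absolutely almost simple and simply connected. Let $G_0$ be its split form, let $k$ be the field of constants of $K$, and let $C$ be the projective curve.

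\vskip1mm

{\it Step 2: passage to an orbifold.} By \cite{CGR}, a linear $k$-group $H$ with reductive identity component has a finite $k$-subgroup to which every $H$-torsor over every extension of $k$ reduces. Taking $H = \mathrm{Aut}(G_0)$, we write $G$ as the twist of $G_0$ by a $\Phi$-torsor $\tau$ with $\Phi$ finite. After shrinking, this holds over $\mathfrak{X}$. Let $\Phi'$ be such a finite subgroup for $H = G_0 \rtimes \Phi$, and let $U = \mathfrak{X}_k \subset C$.

Call a closed point $p \in U$ {\it good} if $\tau$ is trivial at $p$ and $\sqrt{-1} \in k(p)$. There are infinitely many good points. Indeed, let $C'' \to C$ be a finite cover that trivializes $\tau$ and whose function field contains $\sqrt{-1}$. Choose a nonconstant function $u$ that generates this field over $K$. For almost all $a \in k$, the fiber $u^{-1}(a) \subset C''$ embeds in $U$, and its points are good.

If $p$ is good, then $G_0$-torsors over $k(p) \otimes_k k_v$ are trivial by Kneser's theorem. Those over $k(p)$ are trivial as well. In the arithmetic case this is the Hasse principle of Kneser, Harder and Chernousov \cite[Ch. 6]{PR}. In the geometric case it follows by applying the definition of a pseudo $S$-closed field to the Weil restriction of the torsor.

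Fix good points $q_1, \ldots, q_h$. Choose $K'$ as in \S\ref{S-2.1}, with ramification indices divisible by $2h|\Phi'|$ at the $q_i$ and at the points of $C \setminus U$. Then every $G$-torsor over $U$ has the same generic fiber as a bundle in a regular component. Indeed, near a point of $C \setminus U$, we reduce the associated $(G_0 \rtimes \Phi)$-torsor over $K$ to $\Phi'$, and extend it to $\cC$ by Abhyankar's lemma. On the formal neighborhood of $q_i$ the torsor is trivial, and there we reglue it using the pushout by $\kappa$ of the line bundle $\cO(\frac{1}{2h}q_i)$.

\vskip1mm

{\it Step 3: conclusion.} Suppose the image is infinite. We obtain bundles $E_1, E_2, \ldots$ whose generic fibers are pairwise nonisomorphic and extend to $\mathfrak{X}$. We may assume that they lie in one regular component $\cM$, which is then defined over $k$. Let $D_0$ be a sum of distinct good points outside $\Sigma$, of degree large enough for $(*)$.

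By Lemmas \ref{L-Bun}(c) and \ref{L-Chain}, we can modify each $E_i$ along $D_0$ so that it becomes semistable. In the arithmetic case, choose $S$ as in \S\ref{S-5}, and enlarge it so that $\mathfrak{X}$ contains the generic point of the fiber at each $v \notin S$. In the geometric case, $S$ is given. By Proposition \ref{P-Local}, after passing to a subsequence, all the $E_i$ are isomorphic outside $D_0$ over $k_v$ for each $v \in S$.

In the arithmetic case, the same holds for $v \notin S$ by Proposition \ref{P-Good}. Then Proposition \ref{P-Ramsey} gives a contradiction.

In the geometric case, Lemma \ref{L-Chain} provides an $e$ such that $Y^e(E_1,E_2)$ has $k_v$-points for all $v \in S$. Let $E_1'$ and $E_2'$ be given by general $k$-points of $\cP_{D_0}(E_1)$ and $\cP_{D_0}(E_2)$. By $(*)$ and Lemma \ref{L-Chains}(b), the variety $Y^{e+2}(E_1',E_2')$ is smooth and geometrically integral. It has $k_v$-points for all $v \in S$, hence a $k$-point. This is again a contradiction.
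\end{proof}

\noindent {\it Proof of Theorems \ref{T-A} and \ref{T-G}.} Discarding finitely many places, we may assume that $V$ comes from a scheme $\mathfrak{X}$ as above. Consider a torsor over $K$ under a reductive $\mathfrak{X}$-group that extends over the valuation ring of $K_v$ for every $v \in V$. By formal gluing and \cite[Th\'eor\`eme 6.13]{CTS}, it extends to $\mathfrak{X}$.

(a) Let $G_s$ be the split form of $G$. A form $G'$ with good reduction determines a homomorphism $\pi_1(\mathfrak{X}) \to \mathrm{Out}(G_s)$ with finite image. The group $\mathrm{Out}(G_s)$ is arithmetic, so it has finitely many conjugacy classes of finite subgroups. Hence there are finitely many such homomorphisms up to conjugacy.

Fix one of them, and let $G_1$ be the corresponding quasi-split $\mathfrak{X}$-group. Each form $G'$ that gives this homomorphism is the twist of $G_1$ by a $G_1^{\rm ad}$-torsor, which is a component of $\mathrm{Isom}(G_1,G')$. By good reduction, this torsor extends at every $v \in V$, and hence to $\mathfrak{X}$. Now apply Theorem \ref{T-Image} to $G_1^{\rm ad}$.

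(b) By twisting, it suffices to consider the kernel. Shrink $\mathfrak{X}$ so that $G$ extends to a reductive $\mathfrak{X}$-group. The torsors in the kernel then extend to $\mathfrak{X}$, and Theorem \ref{T-Image} applies.

(c) By \cite[Theorem 1.1]{CRR2}, there is a divisorial set of places at which all groups in the genus of $G$ have good reduction. So (c) follows from (a). \hfill $\Box$

\end{document}
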